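\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Question}{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\LL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}\newcommand{\bU}{\mathbf U}\newcommand{\bG}{\mathbf\Gamma}
\newcommand{\Ent}{\operatorname{Ent}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

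\title{\bfseries A proof of the Bergelson--Richter disjointness conjecture and dynamical generalizations of Chowla's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated action of $(\N,\cdot)$ and a zero entropy action of $(\N,+)$ are disjoint as soon as one of them is aperiodic. This was conjectured by Bergelson and Richter, and it contains Sarnak's conjecture. We also evaluate the correlations of every order along orbits of finitely generated multiplicative actions. In particular, bounded functions of $\Omega(n+1),\dots,\Omega(n+k)$ are asymptotically uncorrelated, which contains Chowla's conjecture. These results hold for ordinary Ces\`aro averages, with no exceptional scales. The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions.
\end{abstract}

\tableofcontents

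\section{Introduction}

It is expected that the factorization of an integer says nothing, beyond congruences, about its position in a simple additive pattern. Bergelson and Richter \cite{BR} turned this expectation into a dynamical conjecture that extends the disjointness conjecture of Sarnak \cite{S}. The aim of this paper is to prove their conjecture.

Subsection 1.1 states the disjointness theorem. Subsection 1.2 describes the results on correlations from which it follows. We write $\E$ for averages, and $n\sim Z$ means $Z<n\le 2Z$.

\subsection{Disjointness of additive and multiplicative actions}

We use the terminology of \cite{BR}. An \emph{additive system} $(X,T)$ is a continuous self-map of a compact metric space. A \emph{multiplicative system} $(Y,S)$ is a family $(S_n)_{n\in\N}$ of continuous self-maps of a compact metric space with $S_{mn}=S_mS_n$. It is \emph{finitely generated} if $\{S_p:p\text{ prime}\}$ is finite. The \emph{orbit sequences} of these systems are the sequences $f(T^nx)$ and $g(S_ny)$ with $f$ and $g$ continuous.

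Bounded sequences $a$ and $b$ are \emph{asymptotically uncorrelated} if
\[
\E_{n\le N}\,a(n)\overline{b(n)}-\E_{n\le N}\,a(n)\cdot\E_{n\le N}\,\overline{b(n)}\longrightarrow0 .
\]
A system is \emph{aperiodic} if its orbit sequences are asymptotically uncorrelated with all periodic sequences. An additive and a multiplicative system are \emph{disjoint} if each orbit sequence of the one is asymptotically uncorrelated with each orbit sequence of the other. Our first theorem is \cite[Conjecture 1]{BR}.

\begin{Main}\label{A}
Every finitely generated multiplicative system is disjoint from every additive system of zero topological entropy, provided that at least one of the two is aperiodic.
\end{Main}

Bergelson and Richter proved this for nilsystems, and for horocycle flows when the multiplicative system is aperiodic. They also showed that it implies their Conjecture 2. Here is a more concrete consequence. Let $\Omega(n)$ count the prime factors of $n$ with multiplicity, and let $\lambda=(-1)^\Omega$.

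\begin{Corollary}\label{sarnak}
Let $a$ be an orbit sequence of a zero entropy additive system, and let $F\colon\Z\to\mathbb C$ be bounded. Then $a(n)$ and $F(\Omega(n))$ are asymptotically uncorrelated. In particular Sarnak's conjecture holds: $\E_{n\le N}\,a(n)\lambda(n)\to0$.
\end{Corollary}

For logarithmic averages and systems with countably many ergodic measures, the last assertion is due to Frantzikinakis and Host \cite{FH}.

\subsection{Dynamical generalizations of Chowla's conjecture}

Throughout, $h_1,\dots,h_k$ are distinct non-negative integers. For a sequence $b$, let $b^{q,N}(n)$ be the average of $b(m)$ over the $m\le N$ with $m\equiv n \pmod q$.

\begin{Main}\label{B}
Let $b_1,\dots,b_k$ be orbit sequences of finitely generated multiplicative systems. Then, with $q=w!$,
\[
\lim_{w\to\infty}\limsup_{N\to\infty}\Big|\E_{n\le N}\prod_{i}b_i(n+h_i)-\E_{n\le q}\prod_{i}b_i^{q,N}(n+h_i)\Big|=0.
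\]
If the systems are aperiodic, then $\E_{n\le N}\prod_ib_i(n+h_i)=\prod_i\E_{n\le N}\,b_i(n)+o(1)$.
\end{Main}

\begin{Corollary}\label{chowla}
For all bounded $F_1,\dots,F_k\colon\Z\to\mathbb C$,
\begin{equation}\label{functional}
\E_{n\le N}\prod_iF_i(\Omega(n+h_i))=\prod_i\E_{n\le N}F_i(\Omega(n))+o(1).
\end{equation}
In particular Chowla's conjecture holds: $\E_{n\le N}\prod_i\lambda(n+h_i)\to0$. Moreover, if $(X,\mu,T)$ is uniquely ergodic and $x\in X$, then $(T^{\Omega(n+h_1)}x,\dots,T^{\Omega(n+h_k)}x)$ equidistributes with respect to $\mu^{\otimes k}$.
\end{Corollary}

The logarithmic form of Chowla's conjecture was proved for $k=2$ by Tao \cite{T1} and for odd $k$ by Tao and Ter\"av\"ainen \cite{TT}. The case $k=2$ with ordinary averages is a theorem of OpenAI \cite{O2}. Formula \eqref{functional} was conjectured by Charamaras and Richter \cite{CR}, who proved its logarithmic form for $k=2$. Wang and Yi \cite{WY} obtained the case $k=2$ with ordinary averages.

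Theorems \ref{A} and \ref{B} both come from a finitary inverse theorem. In it, and everywhere below, $N$ is a large integer and $\LL=\log\log N$.

\begin{Definition}
A \emph{$d$-coloring} is a partition of the primes $p\ge\LL$ into at most $d$ classes. A function $b\colon\N\to[-1,1]$ is \emph{compatible} with it if $b(pn)=b(p'n)$ for all $n$ whenever $p$ and $p'$ have the same color. We call $b$ \emph{$C$-biased at $z$} if $|\sum_{n\le z,\ n\equiv a\ (t)}b(n)|\ge z/C$ for some $a$ and some modulus $t\le C$.
\end{Definition}

\begin{Main}\label{C}
Given $d$, $h_1,\dots,h_k$ and $\delta>0$, there is $C$ with the following property. Suppose that $N\ge C$, that $b_1,\dots,b_k$ are compatible with a $d$-coloring, and that $|\E_{n\sim N}\prod_ib_i(n+h_i)|\ge\delta$. Then $b_1$ is $C$-biased at some $z\in[N(\log N)^{-C},N(\log N)^C]$.
\end{Main}

\begin{Remark}
The proof has the two halves of Tao's program \cite{T1,T2}: one removes a divisibility condition from a dilated correlation, and then rules out local correlation with nilsequences.

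Tao's entropy decrement handles the first half at most scales. At a prescribed scale we show instead that the functions can be replaced by ones with very few local patterns (Proposition \ref{few}), after which a union bound suffices. This is the main new idea. Auxiliary divisors were used to stay at one scale in the two-point argument of \cite{O2}.

The second half follows the framework of \cite{MRT,MRTTZ}. Lifting local phases to longer intervals, and tracing the descendants of one lifted phase by means of a zero-free region, are ideas of Walsh \cite{W1,W2}; see also Pilatte \cite{P}.
\end{Remark}

\begin{Remark}\label{qrh}
We use one very recent result, the theorem of OpenAI \cite{O1} that \emph{no Dirichlet $L$-function vanishes in $\Re s>7/8$}. It enters only through \eqref{primes}, and any fixed zero-free half-plane would do.
\end{Remark}

For $k=2$, Wang and Yi also proved a stronger conjecture from \cite{CR}, which our argument does not reach.

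\begin{Question}
For $k\ge3$, are $\Omega(n+h_1),\dots,\Omega(n+h_k)$, $n\le N$, asymptotically independent in total variation?
\end{Question}

\paragraph{Structure of the paper.} Section 2 derives Theorem \ref{C} from Theorems \ref{D} and \ref{E}. These are proved in Sections 3 and 4, which are independent of each other. Section 5 contains the proofs of Theorems \ref{A} and \ref{B} and of the corollaries.

\section{The inverse theorem}

We first collect some standard tools, then state the two main ingredients and deduce Theorem \ref{C}. The case $k=1$ is trivial, so we assume $k\ge2$.

\subsection{Proof of Theorem \ref{C}}

For a finite set $\cA$ of primes put $\Sigma(\cA)=\sum_{p\in\cA}1/p$. A \emph{random} element of $\cA$ is chosen with probability proportional to $1/p$, and $\E^{\log}$ is the corresponding average. In $\E_{q\sim Q}$, however, $q$ runs uniformly over primes.

Fix $s\ge1$ and suppose $\Sigma(\cA)\ge1$. Let $n$ run over a progression whose difference is coprime to $\cA$ and whose length exceeds a large power of $\max\cA$. The moment form of the Tur\'an--Kubilius inequality gives
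\begin{equation}\label{TK}
\big\|\E^{\log}_{p\in\cA}\,p1_{p\mid n}-1\big\|_{L^s}\ll_s\Sigma(\cA)^{-1/2}.
\end{equation}
Elliott's inequality (see \cite[Lemma 4.7]{El} and \cite{MRT}) states that for $|a|\le1$ and every interval $I$,
\begin{equation}\label{Ell}
\sum_{p\le|I|^{1/2}}\frac1p\big|\E_{n\in I}\,a(n)-\E_{n\in I/p}\,a(pn)\big|^2\ll1.
\end{equation}

A \emph{nilsequence} is a sequence $F(g(n)\Gamma)$. Here $G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice, $F$ is Lipschitz on $G/\Gamma$, and $g\colon\R\to G$ is a polynomial map. Its \emph{type} consists of $G/\Gamma$, $F$, and a bound on the degree of $g$.

\begin{Lemma}\label{dual}
Let $\epsilon>0$ and let $Q$ be large. For $[-1,1]$-valued functions $\theta,\phi_2,\dots,\phi_k$ and an interval $I$ of length $Q$, the function
\[
D(n)=\E_{q\sim Q}\,\theta(q)\prod_{i\ge2}\phi_i\big(n+(h_i-h_1)q\big)
\]
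is within $\epsilon$, in normalized $L^2(I)$, of a $[-1,1]$-valued nilsequence. Its type belongs to a finite list depending only on $\epsilon$ and the $h_i$. After translating $I$ to the origin, the nilsequence can be taken from a list of $Q^{O(1)}$ sequences.
\end{Lemma}

Given a $d$-coloring, call a set $\cA$ of primes \emph{$L$-wide} if it is monochromatic, satisfies $\Sigma(\cA)\ge L$, and lies in an interval $[A,A^K]$ with $K=e^{2dL}$. We call $A$ its \emph{base}. By Mertens' theorem, every such interval with $A\ge\LL$ contains an $L$-wide set.

\begin{Main}\label{D}
Given $d$, $h_1,\dots,h_k$, $\delta>0$ and $C\ge2$, there are $M$, $C'$ and $L\ge C$ such that the following holds for large $N$. Every $d$-coloring admits $L$-wide sets $\cQ_1,\dots,\cQ_M\subset[(\log N)^C,(\log N)^{C'}]$, all of one color, such that all compatible $f_1,\dots,f_k$ satisfy
\[
\Big|\E_{m\le M}\,\E^{\log}_{q\in\cQ_m}\,\E_{n\sim qN}\,(q1_{q\mid n}-1)\prod_if_i(n+h_iq)\Big|\le\delta.
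\]
\end{Main}

\begin{Main}\label{E}
Given $d$, $\delta>0$ and a type of nilsequence, there is $C$ with the following property. Suppose that $N\ge C$, that $(\log N)^C\le H\le\exp(\LL^2)$, that $f$ is compatible with a $d$-coloring, and that
\[
\int_{HN}^{5HN}\sup_g\big|\E_{n\in[y,y+H]}\,f(n)F(g(n)\Gamma)\big|\,dy\ge\delta HN.
\]
Then $f$ is $C$-biased at some $z\in[HN/C,CHN]$.
\end{Main}

For multiplicative functions, results of this kind were proved for $H\ge N^\epsilon$ in \cite{MRTTZ}. Under the generalized Riemann hypothesis, Walsh \cite{W2} treated linear phases when $\log H/\LL\to\infty$.

\begin{proof}[Proof of Theorem \ref{C} assuming Lemma \ref{dual} and Theorems \ref{D} and \ref{E}]
Apply Theorem \ref{D} with $\delta/2$ and a large constant $C_0$. If $n$ has a prime factor $p$ of the color of the $\cQ_m$, put $f_i(n)=b_i(n/p)$. Otherwise put $f_i(n)=0$. Since $b_i$ is compatible, $f_i$ is well defined and compatible, and $f_i(qn)=b_i(n)$ for $q\in\cQ_m$. Hence for some $m$,
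\[
\Big|\E^{\log}_{q\in\cQ_m}\E_{n\sim qN}\prod_if_i(n+h_iq)\Big|\ge\delta/2.
\]
Because $\cQ_m$ is wide, we can write
\begin{equation}\label{dyadic}
\E^{\log}_{q\in\cQ_m}=\sum_{Q\text{ a power of }2}c_Q\,\E_{q\sim Q}\,\theta_Q(q),\qquad |\theta_Q|\le1_{\cQ_m},\quad \sum_Q|c_Q|\ll_d1.
\end{equation}
So the average for one value of $Q$ is $\gg\delta$. Substitute $n-h_1q$ for $n$ and cut the range of $n$ into intervals of length $Q$, with an arbitrary offset. On each interval, the condition $n-h_1q\sim qN$ is independent of $n$ for all but $O(1)$ primes $q$.

Lemma \ref{dual} now shows that $f_1$ satisfies the hypothesis of Theorem \ref{E} with $H=Q$, for a type and a lower bound that do not depend on $C_0$. Let $C_1$ be the resulting constant and take $C_0$ large in terms of $C_1$. Then $f_1$ is $C_1$-biased at some $z\asymp QN$. By \eqref{TK},
\[
\sum_{n\le z,\ n\equiv a\ (t)}f_1(n)=\E^{\log}_{q\in\cQ_m}\,q\sum_{n\le z/q,\ qn\equiv a\ (t)}b_1(n)+O(zL^{-1/2}).
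\]
Thus $b_1$ is $2C_1$-biased at $z/q$ for some $q\in\cQ_m$.
\end{proof}

\subsection{Proof of Lemma \ref{dual}}

The argument is standard; compare \cite{FHK,T2}. For bounded $\phi$ on $I$, Cauchy--Schwarz gives
\[
|\E_{n\in I}\phi(n)D(n)|^2\le\E_{q\sim Q}\Psi(q),\qquad \Psi(q)=\Big|\E_{n\in I}\phi(n)\prod_{i\ge2}\phi_i(n+(h_i-h_1)q)\Big|^2.
\]
By the generalized von Neumann inequality, the average of $\Psi$ against any weight is controlled by a Gowers norm of that weight. The $W$-tricked von Mangoldt function is close to $1$ in every Gowers norm \cite{GT1,GT3,GTZ}. As $\Psi\ge0$, its average over primes is therefore at most $\eta$ plus $O_\eta(1)$ times its average over all integers up to $2Q$, for any fixed $\eta>0$. A second use of the von Neumann inequality shows that the latter average is small when $\|\phi\|_{U^k(I)}$ is small.

The arithmetic regularity lemma \cite{GT4} writes $D$ as a nilsequence of bounded complexity, plus an $L^2$-small function, plus a bounded function $\phi$ of tiny $U^k$ norm. This $\phi$ is nearly orthogonal to $D$ and to the nilsequence, so it is small in $L^2$. A compactness argument gives finitely many types. Finally, reduce the coefficients of $g$ modulo $\Gamma$ and round them to multiples of a large negative power of $Q$. \qed

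\section{Removing divisibility at a prescribed scale}

This section proves Theorem \ref{D}. Subsection 3.1 states two technical results and Subsection 3.2 deduces the theorem from them. Their proofs occupy Subsections 3.3 and 3.4.

Implied constants depend only on $d$ and the $h_i$. The exceptions are exponents written $O(1)$ and the rates in $o(1)$, which may depend on every parameter other than $N$. To \emph{clip} a function is to project its values onto $[-1,1]$.

\subsection{Functions with few patterns}

Let $\cU$ be a Cartesian product of $\LL^{O(1)}$ sets of primes below $\LL^{O(1)}$, and let $|u|$ be the product of the entries of $u\in\cU$. In $\E_u$ the entries are independent random primes. We consider functions $G(w,u)$ on $\N\times\cU$ that vanish for $w>N\exp(\LL^{O(1)})$, extended by zero to non-integer $w$.

\begin{Definition}
The \emph{pattern} of $G$ at $y\in\N$ is the function
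\[
(m,u)\longmapsto 1_{0\le m\le y/N}\;G\Big(\frac{y+m}{|u|},u\Big)
\]
on $\Z\times\cU$. The \emph{entropy} $\Ent(G)$ is the logarithm of the number of distinct patterns.
\end{Definition}

Only $\exp(\LL^{O(1)})$ pairs $(m,u)$ ever matter. At an entropy cost of $\LL^{O(1)}$ we may record the residue of $y$ to a modulus of size $\exp(\LL^{O(1)})$, and its position among $\exp(\LL^{O(1)})$ given thresholds. We call this \emph{side information}. Its cost is negligible, since all our entropy bounds exceed $(\log N)^{1/20}$. Up to this cost, the following rules hold.
\begin{itemize}
\item[(E1)] A pointwise function of several $G$'s has at most the sum of their entropies. Multiplication by a step function of $w$ with $\exp(\LL^{O(1)})$ steps does not increase entropy.
\item[(E2)] Replacing $G(w,u)$ by $G(aw,u)$, or freezing an entry of $u$ at a value $a$, does not increase entropy. Indeed, the new pattern at $y$ is read from the old one at $ay$.
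\item[(E3)] If an entry of $u$ takes $t$ values $p$, then $\Ent(G)$ is at most $t$ times the largest entropy obtained by freezing it. Indeed, use the frozen patterns at the points $\lceil y/p\rceil$.
\end{itemize}

For a random prime $p$ in an $L$-wide set with base $A$, and $t\le A^{1/2}$, the Brun--Titchmarsh inequality gives
\begin{equation}\label{BT}
\mathbb P\big(p\sim x,\ p\equiv c \ (\mathrm{mod}\ t)\big)\ll\frac1{L\varphi(t)\log x}.
\end{equation}
The \emph{reference measure} of this wide set at scale $Z$ is the probability measure on $\{w\in\N:A^{1/2}\le Z/w\le A^{2K}\}$ proportional to $1/(w'\log(Z/w'))$, where $w'$ is $w$ rounded down to a power of $1+1/\LL$. It is a step function of size $\asymp1/(Lw\log(Z/w))$.

For a random positive integer $a$, put $T_ag(n)=\E\,a1_{a\mid n}\,g(n/a)$. We need a random integer $\alpha$ built from the following data.
\begin{itemize}
\item An integer $j$ and a monochromatic set $\cP\subset[P,P^2]$ with $\Sigma(\cP)\ge1/(2d)$, where $\LL^2\le P\le\LL^{O(1)}$.
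\item The number $s=\lfloor\LL^{1/2}\rfloor$, a constant $J$ with $s^J\ge P^{2jk+1}$, and a constant $L'\ge J$.
\item $L'$-wide sets $\cA_1,\dots,\cA_J$ below $\LL^{O(1)}$, the base of $\cA_l$ being at least $(P^{2jk}\prod_{l'<l}\max\cA_{l'})^2$.
\end{itemize}
Let $\alpha$ be the product of $j$ random primes from $\cP$ and one from each $\cA_l$, all independent. For $g=(g_1,\dots,g_k)$ set
\[
\Lambda_q(g)=\frac1{qN}\sum_{n\sim qN}\prod_iT_\alpha g_i(n+h_iq),\qquad \Lambda(g)=\E_q\,\theta(q)\Lambda_q(g).
\]
Here $\theta$ takes values in $[-1,1]$. Either $q=Q=1$, or $q\sim Q$ runs over primes with $\log N\le Q\le(\log N)^{O(1)}$. Let $\rho$ be the reference measure of $\cA_J$ at scale $QN$.

\begin{Proposition}\label{few}
Let $j$ be large in terms of $\delta>0$ and $K_0$, and let $r\le K_0\LL/\log P$. Then for large $N$, all $g_1,\dots,g_k\colon\N\to[-1,1]$ and every $i$,
\[
|\Lambda(g)|\ll\delta+\delta^{-1}\Big(\sup_G\ \E_u\int g_i(w)G(w,u)\,d\rho(w)\Big)^{1/2}.
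\]
The supremum is over all $G\colon\N\times\cP^r\to[-1,1]$ with $\Ent(G)\le2(\log N)^{1/5}$.
\end{Proposition}

The point is that the entropy bound does not depend on $K_0$, although a pattern may have about $(\log N)^{K_0}$ entries. For functions with so few patterns, divisibility can be removed directly.

\begin{Lemma}\label{union}
Let $r\le\LL$, and let $c_i\colon\N\times\cP^r\to[-1,1]$ have entropy at most $(\log N)^{1/3}$. Let $a_1,\dots,a_k$ have no prime factor below $\LL$, and suppose $a=a_1\cdots a_k\le P^{r/4}$. Let $Q$ be a power of $2$ with $\log N\le Q\le(\log N)^{O(1)}$, and let $|\theta|\le1$ vanish on the divisors of $a$. Then, uniformly in these data,
\[
\E_{q\sim Q}\,\E_u\,\frac{\theta(q)a}{qN}\sum_{n\sim qN}(q1_{q\mid n}-1)\prod_ic_i\Big(\frac{n+h_iq}{a_i},u\Big)=o(1).
\]
\end{Lemma}

\subsection{Proof of Theorem \ref{D} assuming Proposition \ref{few} and Lemma \ref{union}}

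It suffices to obtain the bound $O(\delta)$. Put $\epsilon=\delta^8$ and $M=\lceil1/\epsilon\rceil$, and let $L\ge C$ be large in terms of $M$. Choose $L$-wide sets in $dM$ consecutive disjoint intervals above $(\log N)^C$. Some $M$ of them have the same color; call these $\cQ_1,\dots,\cQ_M$, in increasing order.

Choose an $L$-wide set $\mathcal B$ with base $(\prod_m\max\cQ_m)^L$, and let $\nu$ be its reference measure at scale $N$. For $m\le M+1$ let $a^m$ be the product of independent random primes, one from each of $\mathcal B,\cQ_1,\dots,\cQ_{m-1}$. Thus $a^m\le(\log N)^{C'}$ for a constant $C'$.

Take $j$ from Proposition \ref{few} with $K_0=2^{M+4}kC'$. Fix $\cP$ and $\alpha$ as above, with $L'$ large in terms of $J$ and $\epsilon$. We will vary $\cP$ in Step 4. Put
\[
r_m=2^{M+1-m}\lceil8kC'\LL/\log P\rceil,\qquad \Lambda^m_q(c)=\Lambda_q(T_{a^m}c_1,\dots,T_{a^m}c_k).
\]

\step{Step 1: a seminorm controlling $\Lambda_q^m$.} Let
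\[
\|\phi\|_*=\sup_G\ \E_u\int\phi(w)G(w,u)\,d\nu(w),
\]
where $G\colon\N\times\cP^{r_1}\to[-1,1]$ has entropy at most $(\log N)^{1/4}$. We claim that for $Q\le\max\cQ_M$, all $c_1,\dots,c_k\colon\N\to[-1,1]$ and every $i$,
\begin{equation}\label{control}
|\E_q\,\theta(q)\Lambda_q^m(c)|\ll\delta+\delta^{-1}(\|c_i\|_*+\epsilon)^{1/2}.
\end{equation}

Write $a=a^m$. Clipping $T_ac_i$ changes it by at most $|T_a1-1|$. By \eqref{TK}, this costs $O(\epsilon)$ in $L^1(\rho)$. It also costs $O(\epsilon)$ in $\Lambda_q$, because $n$ runs over a progression once the $k$ copies of $\alpha$ are fixed. So by Proposition \ref{few} it is enough to bound
\[
\E_u\int T_ac_i\cdot G\,d\rho=\sum_I\E_a\,\E_u\sum_{w\in I}a\rho(aw)\,c_i(w)\,G(aw,u)
\]
by $O(\|c_i\|_*)$. Here $I$ runs over $\LL^{O(1)}$ dyadic intervals inside $\supp\nu$.

Put $\mu(a,I)=\max_{w\in I}a\rho(aw)/\nu(w)$. Applying \eqref{BT} to the prime from $\mathcal B$ gives $\E_a\mu(a,I)\ll1$. On each $I$, among the $[-1,1]$-valued functions
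\[
\frac{a\rho(aw)}{\mu(a,I)\nu(w)}\,G(aw,u),
\]
choose the one that correlates best with $c_i$. Glue these choices together. By (E1) and (E2) the result has entropy at most $(\log N)^{1/4}$, and \eqref{control} follows.

\step{Step 2: approximation.} By compatibility, $f_i^m(w)=f_i(\alpha a^mw)$ does not depend on the values taken by $\alpha$ and $a^m$. Also $f_i^{m+1}(w)=f_i^m(qw)$ for $q\in\cQ_m$.

Let $c^m=(c_i^m)_i$ minimize
\[
\|f^m-c\|^2=\sum_i\E_u\int|f_i^m(w)-c_i(w,u)|^2\,d\nu(w)
\]
over functions $c_i\colon\supp\nu\times\cP^{r_m}\to[-1,1]$ of entropy at most $4^m(\log N)^{1/4}$. Call the minimum $e_m$, and put $\iota_m=|e_m-e_{m+1}|+\epsilon$.

For $q\in\cQ_m$ we have $\nu(n/q)=(1+O(1/L))q\nu(n)$, apart from boundary terms of mass $O(1/L)$. So \eqref{TK} gives, for bounded $\phi$,
\begin{equation}\label{dilate}
\E^{\log}_{q\in\cQ_m}\int\phi(qw)\,d\nu(w)=\int\phi\,d\nu+O(\epsilon).
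\end{equation}
Let $c'$ be a $[-1,1]$-valued tuple on $\supp\nu\times\cP^{r_{m+1}}$ of entropy at most $3\cdot4^m(\log N)^{1/4}$. By (E2), each $c'(q\,\cdot)$ competes in the definition of $e_{m+1}$. Hence
\begin{equation}\label{compete}
\|f^m-c'\|^2=\E_q^{\log}\|f^{m+1}-c'(q\,\cdot)\|^2+O(\epsilon)\ge e_{m+1}-O(\epsilon).
\end{equation}

Split $u\in\cP^{r_m}$ into halves $(u_1,u_2)$. Taking $c'=c^m$ with $u_2$ frozen gives $e_{m+1}\le e_m+O(\epsilon)$. Since $0\le e_m\le k$, we get $\E_m\iota_m\ll\epsilon$.

Next take $c'$ to be the mean of two such functions, frozen at independent values $u_2$ and $u_2'$. By \eqref{compete} and the parallelogram law, resampling $u_2$ changes $c^m$ by $O(\iota_m^{1/2})$ in norm. The same holds for $u_1$. Thus $c^m$ is within $O(\iota_m^{1/2})$ of $\bar c^m(w)=\E_uc^m(w,u)$.

We deduce that
\begin{equation}\label{approx}
\E_u\|f_i^m-c_i^m(\cdot,u)\|_*+\E^{\log}_{q\in\cQ_m}\E_u\|f_i^{m+1}-c_i^m(q\,\cdot,u)\|_*\ll\iota_m^{1/2}.
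\end{equation}
Indeed, by the last paragraph and \eqref{dilate} we may pass freely between $c^m$ and $\bar c^m$. Let $G$ attain $\|f_i^m-\bar c_i^m\|_*$. By freezing entries we may assume that $G$ depends only on $(w,u_1)$. Apply \eqref{compete} with $c_i^m$ replaced by the clipped function $c_i^m+\iota_m^{1/2}G$, freeze $u_2$, and average over it. Clipping does not increase the distance to $f_i^m$, so expanding the square bounds the first term of \eqref{approx}. For the second term choose a test function $G_q$ for each $q$, and compare the clipped function $c_i^m(q\,\cdot)+\iota_m^{1/2}G_q$ directly with the minimum $e_{m+1}$.

\step{Step 3: comparison.} With $q\in\cQ_m$, we have
\[
\Lambda_1^m(f^{m+1})\approx\E_q^{\log}\E_u\Lambda_1^m\big(c^m(q\,\cdot,u)\big)\approx\E_q^{\log}\E_u\Lambda_q^m\big(c^m(\cdot,u)\big)\approx\E_q^{\log}\Lambda_q^m(f^m).
\]
The first and third errors are $O(\delta+\delta^{-1}\iota_m^{1/4})$. This follows from \eqref{control}, \eqref{approx} and \eqref{dyadic}, on replacing one function at a time. The middle error is $o(1)$ by Lemma \ref{union}, applied with $a_1,\dots,a_k$ the values of $k$ copies of $\alpha a^m$. Their product is at most $(\log N)^{2kC'}\le P^{r_m/4}$ and is coprime to $\cQ_m$. On average over $m$, the total error is $O(\delta)$.

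\step{Step 4: removing the weights.} Put $W=T_{\alpha a^m}1$. Then $T_{\alpha a^m}f_i^m=Wf_i$ and $T_{\alpha a^m}f_i^{m+1}=Wf_i(q\,\cdot)$. So the two ends of the chain in Step 3 are the two terms in Theorem \ref{D}, with each function weighted by $W$.

By \eqref{TK}, the factors of $W$ that come from wide sets can be replaced by $1$ at a cost $O(\epsilon)$. The remaining factor $W_\cP$ comes from the $j$ primes in $\cP$. It is at most $(2d\,\Omega_\cP)^j$, where $\Omega_\cP$ counts prime factors in $\cP$. Hence, for $q=1$ or $q\in\cQ_m$, the weight $\prod_iW_\cP(n+h_iq)$ has second moment $O_j(1)$. Its mean is $1-o(1)$, and its period is $\exp(\LL^{O(1)})$ and composed of primes in $\cP$.

Now run the argument with $P=\LL^{2\cdot3^l}$ for $l=1,\dots,l_0$. The sets $\cQ_m$ and the number $j$ do not change. The $l_0$ weights have coprime periods, so their mean is $1+O(\delta)$ in $L^2$ when $l_0$ is large in terms of $j$ and $\delta$. Averaging over $l$ completes the proof. \qed

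\subsection{Proof of Lemma \ref{union}}

We may assume that the $a_i$ are pairwise coprime, since otherwise the sum is empty. We will save a power of $\log N$, so we may restrict to $|u|\sim U$ with $U$ a power of $2$. Write $|u|n=y+m$ with $0\le m<QU$. The expression becomes $(NQU)^{-1}\sum_{y\asymp NQU}\E_{q\sim Q}S_q(y,\kappa_y)$, where
\[
S_q(y,\kappa)=\frac{\theta(q)a}q\,\E_u1_{|u|\sim U}\sum_{0\le m<QU}(q1_{q\mid y+m}-1)\,\kappa(q,u,m)\prod_i1_{a_i|u|\ \mid\ y+m+h_iq|u|}.
\]
The array $\kappa_y$ records the products $1_{n\sim qN}\prod_ic_i$, and its entries lie in $[-1,1]$.

All the numbers $(y+m+h_iq|u|)/a_i$ equal $(1+O(1/N))y/a_i$. So $\kappa_y$ is determined by side information and $O(1)$ patterns of each $c_i$. There are thus $\exp(O((\log N)^{1/3}))$ possible arrays.

Split the primes $q\sim Q$ into groups of size $t\asymp(\log N)^{1/2}$. Fix a group and discard the divisors of $a$. Let $q_0$ be $a$ times the least common multiple of the $|u|$. For fixed $\kappa$, the sum $\sum_qS_q(y,\kappa)$ over the group has period $q_0\prod q=N^{o(1)}$. So in bounding $\max_\kappa|\sum_qS_q(y,\kappa)|$ we may take $y$ uniform modulo this period.

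Given $y\bmod q_0$, the summands are independent and have mean zero. Let $S_q^+(y)$ be the majorant obtained by replacing $\theta$ and $\kappa$ by $1$, and the term $-1$ by $+1$. Symmetrization and the maximal inequality for finitely many sums of random signs give
\[
\E_y\max_\kappa\Big|\sum_qS_q(y,\kappa)\Big|\ll(\log N)^{1/6}\Big(\sum_q\E_yS_q^+(y)^2\Big)^{1/2}.
\]
It now suffices to show that $\E_yS_q^+(y)^2\ll1$, because the right side is then $\ll t(\log N)^{-1/12}$.

The function $S_q^+/2$ is an average of functions $a\,\E_u1_{|u|\sim U}1_{\mathcal E_u}$, where $\mathcal E_u$ is the event that $[y,y+QU)$ meets a given residue class modulo $aq|u|$. With $g=\gcd(|u|,|u'|)$, the Chinese remainder theorem gives
\[
\mathbb P(\mathcal E_u\cap\mathcal E_{u'})\le\frac{QU(1+QU/(aqg))}{aq|u||u'|/g}\le\frac g{aU}+\frac1{a^2}.
\]
Each prime of $\cP$ has probability at most $2d/P$, and $r\le P^{1/2}$. Therefore
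\[
\E_u\frac{g}{|u|}\le\Big(\frac{2dr+1}P\Big)^r\le P^{-r/4}\le\frac1a,
\]
and the required bound follows. \qed

\subsection{Proof of Proposition \ref{few}}

We view $\Lambda$ as a sum over the edges of a hypergraph. The primes from the $\cA_l$ make the degrees so large that we can prescribe the $\cP$-factors of the other vertices of an edge. This lets us enlarge the patterns, one entry at a time, with a total loss of order $1/j$.

\step{Step 1: the hypergraph.} Put $\mathcal G=\prod_l\cA_l^s$, and give
\[
\mathcal V=\supp\rho\times\mathcal G\times\cP^{r+j}
\]
the product probability measure. Norms and inner products refer to $L^2(\mathcal V)$. The first $r$ positions in $\cP^{r+j}$ are called \emph{shared}, and $\Pi$ denotes the set of the last $j$.

To form edges, choose at random $q$, a uniform $\tau\in\{1,\dots,s\}^J$, tuples $\mathbf p\in\cP^r$ and $\mathbf p_1,\dots,\mathbf p_k\in\cP^j$, and $\gamma_1,\dots,\gamma_k\in\mathcal G$. The $\gamma_i$ are independent in the $J$ positions $(l,\tau_l)$ and equal in all others. Let $\alpha_i$ be $|\mathbf p_i|$ times the product of those $J$ entries of $\gamma_i$. Each $n\sim qN$ with $\alpha_i\mid n+h_iq$ for all $i$ gives an edge of mass $\alpha_1\cdots\alpha_k/(qN)$, with vertices
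\[
v_i=\big((n+h_iq)/\alpha_i,\ \gamma_i,\ \mathbf p,\ \mathbf p_i\big).
\]
Integrating $\theta(q)\prod_iG_i(v_i)$ over the edges extends $\Lambda$ to functions on $\mathcal V$.

Condition on $\omega_1=(q,\mathbf p_2,\dots,\mathbf p_k)$. The mass of the edges with $v_1=(w,\gamma_1,\mathbf p,\mathbf p_1)$ then has density
\[
\deg_{\omega_1}(v_1)=\E_{\tau,\gamma_2,\dots,\gamma_k}\ \frac{\alpha_1\,1_{\alpha_1w-h_1q\sim qN}}{qN\rho(w)}\prod_{i\ge2}\alpha_i1_{\alpha_i\mid\alpha_1w+(h_i-h_1)q}.
\]
We claim that $\|\deg_{\omega_1}\|\ll1$.

Write $\alpha_2\cdots\alpha_k=tb$ with $t=|\mathbf p_2|\cdots|\mathbf p_k|\le P^{2jk}$. The divisibility conditions force the $\alpha_i$ to be pairwise coprime, so $b$ is squarefree. They place $w$ in one reduced class modulo $tb$. Expand the square, marking the second copy by primes. A non-zero term requires
\begin{equation}\label{match}
\alpha_1\asymp\alpha_1',\qquad\alpha_1\equiv\alpha_1'\pmod t.
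\end{equation}
Its sum over $w$ is then $\ll L'(\log\alpha_1)\,t\gcd(b,b')$. The last factor is independent of $\alpha_1,\alpha_1'$. Restricted to squarefree $b,b'$, it has expectation at most
\[
\prod_l\prod_{p\in\cA_l}\Big(1+\frac{k^2}{p\,\Sigma(\cA_l)^2}\Big)\le e^{Jk^2/L'}\ll1.
\]
Note that $\varphi(t)\asymp t$. There are three cases.
\begin{itemize}
\item If $\tau_J\ne\tau_J'$, then \eqref{match} has probability $\ll1/(L't\log\alpha_1)$ given $\alpha_1$, by \eqref{BT}. This case contributes $O(1)$.
\item The case $\tau_J=\tau_J'$, $\tau\ne\tau'$ has probability at most $1/s$. The congruence still has probability $\ll1/t$ by \eqref{BT}, so this case contributes $o(1)$.
\item The case $\tau=\tau'$ has probability $s^{-J}\le1/(tP)$ and contributes $o(1)$.
\end{itemize}
This proves the claim. Define $\omega_i$ and $\deg_{\omega_i}$ in the same way for the other indices.

Delete all edges with $\deg_{\omega_i}(v_i)>1/\delta$ for some $i$. This removes mass $O(\delta)$. Let $\Lambda'$ be the resulting form. If all arguments except the $i$-th and the $i'$-th are bounded by $1$, then
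\begin{equation}\label{bilinear}
|\Lambda'(G_1,\dots,G_k)|\le\delta^{-1}\|G_i\|\,\|G_{i'}\|.
\end{equation}

\step{Step 2: dual functions.} For a set $C$ of positions in $\cP^{r+j}$, let $\Ent_C(G)$ be the largest entropy obtained by freezing the positions outside $C$. The index set is then $\cU=\mathcal G\times\cP^C$. Conditioning on $\omega=\omega_1$ gives functions $F_\omega$ on $\mathcal V$ with
\[
\Lambda'(\phi,G_2,\dots,G_k)=\E_\omega\langle\phi,F_\omega\rangle\qquad\text{for all }\phi.
\]
Suppose that all of $G_2,\dots,G_k$ except possibly $G_i$ are bounded by $1$, and that $C$ consists of shared positions. We claim that
\begin{equation}\label{force}
\E_\omega\|F_\omega\|\le\delta^{-1}\|G_i\|,\qquad\Ent_{C\cup\Pi}(F_\omega)\ll\max_{i'\ge2}\Ent_C(G_{i'})+\LL^{O(1)}.
\end{equation}
The first bound follows from Cauchy--Schwarz and the degree bounds at $v_1$ and $v_i$.

For the second, consider an entry $(m,u)$ of the pattern of $F_\omega$ at $y$, and an edge through the corresponding vertex. Since $u$ includes $\mathbf p_1$, the number $u^*=|u|/\alpha_1$ is an integer, and $y+m=u^*(n+h_1q)$. In particular $qu^*\asymp y/N$. When $G_i$ is frozen outside $C$, its value at $v_i$ sits at the location
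\[
\frac{u^*(n+h_iq)}{|\mathbf p_i|}=\big(1+O(1/N)\big)\frac y{|\mathbf p_i|}.
\]
The tuple $\mathbf p_i$ is fixed by $\omega$, so all these values are read from $O(1)$ patterns. The edges and their masses, including the deletion rule, depend only on congruences and step functions. They are therefore determined by side information. This proves \eqref{force}. The same holds with any index in place of $1$.

\step{Step 3: best approximations.} Let $C$ and $S$ be disjoint sets of positions. Let $\mathcal K(C,S,x)$ be the class of functions $G\colon\mathcal V\to[-1,1]$ with
\begin{equation}\label{class}
\Ent_C(G)\le e^x\qquad\text{and}\qquad\Ent_{C\cup\{l\}}(G)\le e^x\quad\text{for every }l\in S.
\end{equation}
Let $G(C,S,x)$ be the tuple of best approximations to $g_1,\dots,g_k$ from this class, and let $e(C,S,x)\in[0,k]$ be the total squared error. The $g_i$ depend only on $w$. By symmetry, $e(C,S,x)$ therefore depends only on $|C|$, $|S|$ and $x$.

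Let $\E_x$ be the average over $x\in[\LL/10,\LL/5]$. For a large constant $c_0$, put $\iota(C,S,x)=e(C,S,x)-e(C,S,x+c_0)$. Then $\E_x\iota\ll1/\LL$.

Call a real function $F$ \emph{admissible} for $(C,S,x)$ if it satisfies \eqref{class} with $O(e^x)$ in place of $e^x$. With $G=G(C,S,x)$, the clipped function $G_i+tF$ lies in $\mathcal K(C,S,x+c_0)$ for every real $t$. Optimizing $t$ gives
\begin{equation}\label{orth}
|\langle g_i-G_i,F\rangle|\le\iota(C,S,x)^{1/2}\|F\|.
\end{equation}
Let $G'$ be the best approximation from a subclass, with error $e'$. Taking $F=G_i-G_i'$ in \eqref{orth} shows that
\begin{equation}\label{nested}
\|G-G'\|^2\ll e'-e(C,S,x)+\iota(C,S,x).
\end{equation}

Now fix $C=\{1,\dots,l-1\}$ with $l\le r$, and put $\beta=3\log P$. By (E3), $\mathcal K(C,\emptyset,x-\beta)\subset\mathcal K(C,S,x)$ for every $S$. So $\E_xe(C,S,x)$ increases by $O(\beta/\LL)$ in total as $|S|$ goes from $0$ to $j$, and one of the $j$ increments is $O(\beta/(j\LL))$. By symmetry, we may realize that increment by adding the \emph{shared} position $l$ to a set $S\subset\Pi$. Put
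\[
G^0=G(C,\emptyset,x),\quad G^1=G(C,S,x),\quad G^2=G(C,S\cup\{l\},x),\quad G^3=G(C\cup\{l\},\emptyset,x).
\]
The class of $G^2$ lies between $\mathcal K(C\cup\{l\},\emptyset,x-\beta)$ and the class of $G^3$. Hence \eqref{nested} gives, for large $N$,
\begin{equation}\label{dist}
\E_x\|G^0-G^1\|^2+\E_x\|G^2-G^3\|^2\ll\frac\beta\LL,\qquad\E_x\|G^1-G^2\|^2\ll\frac\beta{j\LL}.
\end{equation}

\step{Step 4: adding one shared position.} To make all errors of second order, we use the corrected form
\[
\tilde\Lambda(G)=\Lambda'(G)+\sum_i\Lambda'(G_1,\dots,g_i-G_i,\dots,G_k).
\]
Consider a segment $G^{(t)}=G+tD$, $0\le t\le1$. The derivative of $\tilde\Lambda(G^{(t)})$ is a sum over pairs $i\ne i'$. The term for $(i,i')$ is $\Lambda'$ evaluated with $g_i-G_i^{(t)}$ in place $i$, with $D_{i'}$ in place $i'$, and with $G^{(t)}$ elsewhere. Write this term as $\E_\omega\langle g_i-G_i^{(t)},F_\omega\rangle$. Let $\iota$ be the sum of the four quantities $\iota(\cdot,\cdot,x)$ belonging to $G^0,\dots,G^3$.

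From $G^0$ to $G^1$, both endpoints have $\Ent_C\le e^x$. By \eqref{force}, $\Ent_{C\cup\Pi}(F_\omega)\ll e^x$. As $S\subset\Pi$, rule (E2) makes $F_\omega$ admissible for both endpoints. Now $g_i-G_i^{(t)}$ is a convex combination of $g_i-G_i^0$ and $g_i-G_i^1$. So \eqref{orth} bounds the derivative by $O(\delta^{-1}\iota^{1/2}\|D\|)$.

From $G^2$ to $G^3$, both endpoints have $\Ent_{C\cup\{l\}}\le e^x$. Hence $\Ent_{C\cup\{l\}\cup\Pi}(F_\omega)\ll e^x$. Again $F_\omega$ is admissible for both endpoints, and the same bound holds.

From $G^1$ to $G^2$, we only know that $F_\omega$ is admissible for $G^1$. Here we write $g_i-G_i^{(t)}=(g_i-G_i^1)-tD_i$ and use \eqref{orth} and \eqref{bilinear}. The derivative is $O(\delta^{-1}\iota^{1/2}\|D\|+\delta^{-1}\|D\|^2)$.

Together with \eqref{dist} and Cauchy--Schwarz, these bounds give
\[
\E_x|\tilde\Lambda(G^0)-\tilde\Lambda(G^3)|\ll\frac{\sqrt\beta+\beta/j}{\delta\LL}.
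\]
The sum over $l\le r\le3K_0\LL/\beta$ is $\ll K_0/(\delta j)+o(1)\ll\delta$. Moreover, \eqref{force} and \eqref{orth} show that $\E_x|\tilde\Lambda(G)-\Lambda'(G)|=o(1)$ when $G=G(C,\emptyset,x)$ and $C$ is shared. Put $G^-=G(\emptyset,\emptyset,x)$ and $G^+=G(\{1,\dots,r\},\emptyset,x)$. We have proved that
\begin{equation}\label{ends}
\E_x|\Lambda(G^-)-\Lambda'(G^+)|\ll\delta.
\end{equation}

\step{Step 5: the two ends.} We claim that $\E_x|\Lambda(g)-\Lambda(G^-)|\ll\delta$. The difference is a sum of $k$ terms such as $\Lambda(\phi,G_2,\dots,G_k)$, with $\phi=g_1-G_1^-$ and $|G_i|\le1$.

Condition on the data $\zeta$ consisting of $\tau$, $\mathbf p$ and the common entries of the $\gamma_i$. Let $G^\zeta(n)$ be the average of $\alpha1_{\alpha\mid n}G(n/\alpha,\dots)$ over the remaining entries. The term becomes $(QN)^{-1}\sum_n\phi^\zeta(n)D^\zeta(n)$, where
\[
D^\zeta(n)=\E_q\,\theta(q)\frac Qq\,1_{n-h_1q\sim qN}\prod_{i\ge2}G_i^\zeta\big(n+(h_i-h_1)q\big).
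\]
The functions $\phi^\zeta$ and $G_i^\zeta$ are dominated by $2T_\alpha1$, whose moments are bounded independently of $N$. Truncate the $G_i^\zeta$ at a large constant and apply Lemma \ref{dual} on intervals of length $Q$, treating the cutoff as in Section 2. If $Q=1$, simply round the values.

With error $O(\delta)$, this replaces $D^\zeta$ by a bounded function $D_*^\zeta$, supported on $n\asymp QN$, whose restriction to each interval comes from a list of $(2Q)^{O(1)}$ sequences. After averaging over $\zeta$, the term is $\langle\phi,F\rangle+O(\delta)$, where
\[
F(v_1)=\E_\tau\frac{\alpha_1D_*^\zeta(\alpha_1w)}{QN\rho(w)}.
\]
We have $|F|\le(\log\LL)^2$ for large $N$. For each $\gamma_1$ and $\tau$, a pattern of $F$ reads $D_*^\zeta$ on $O(1)$ intervals. So $\Ent_\emptyset(F)\le|\mathcal G|\LL^{O(1)}=(\log N)^{o(1)}$. By \eqref{orth}, $\E_x|\langle\phi,F\rangle|=o(1)$, which proves the claim.

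By the claim, \eqref{ends} and \eqref{bilinear}, there is $x$ with $|\Lambda(g)|\ll\delta+\delta^{-1}\|G_i^+\|$. Comparing $G_i^+$ with the zero function gives $\|G_i^+\|^2\le2\langle g_i,G_i^+\rangle$. Finally, freeze the entries in $\mathcal G$ and $\Pi$ at values that maximize this correlation. By (E2), the resulting function on $\N\times\cP^r$ has entropy at most $2(\log N)^{1/5}$. \qed

\section{Nilsequences on polylogarithmic intervals}

This section proves Theorem \ref{E}. Subsection 4.1 sets up a space of local phases and states two technical results. Subsection 4.2 deduces the theorem, and the remaining subsections prove these results.

\subsection{The space of local phases}

Suppose that the theorem fails, and put $Z=HN$. We obtain a sequence of examples with $N\to\infty$ and $\log H/\LL\to\infty$ in which
\begin{equation}\label{unbiased}
\sum_{n\le z,\ n\equiv a\ (t)}f(n)=o(Z)\qquad\text{for fixed $a,t$, uniformly for $z\asymp Z$.}
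\end{equation}
We pass to subsequences freely, and implied constants may depend on the sequence. We may multiply $f$ by the indicator of a fixed residue class. This preserves \eqref{unbiased}, and it preserves compatibility after a bounded refinement of the coloring.

For a suitable $R\asymp N$ put $I_y=[y,(1+1/R)y]$. By hypothesis,
\begin{equation}\label{corr}
\big|\E_{n\in I_y}f(n)F(g_y(n)\Gamma)\big|\gg1
\end{equation}
for a set of $y\asymp Z$ of measure $\gg Z$. Among all subsequences, residue classes, values $R\asymp N$ and types for which this holds, choose one with $\dim G$ minimal. If $G$ is trivial, go directly to Step 4 of Subsection 4.2, with $\phi=1_{I_1}$.

Otherwise, embed $G$ rationally in the group $\mathsf U$ of unipotent upper triangular real $r\times r$ matrices, in such a way that $G\cap\mathsf U(\Z)\subset\Gamma$. Lift $F$ to the compact submanifold $G/(G\cap\mathsf U(\Z))$ and extend it to a Lipschitz function on $\mathsf U/\mathsf U(\Z)$.

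For a large fixed $s$, let $\bU$ be the group of polynomial maps $\R\to\mathsf U$ whose entries on the $m$-th superdiagonal have degree at most $sm$. Let $\bG$ be the subgroup with integer coefficients. The \emph{denominator} of a rational element of $\bU$ is the least common denominator of its coefficients.

Put $\sigma_tg(x)=g(tx)$ and $\bG_p=\sigma_p^{-1}\bG$. Then $[\bG_p:\bG]=p^D$ for a fixed $D$, and $\bG_p\cap\bG_{p'}=\bG$ for distinct primes. The maps $\sigma_p(y,g\bG)=(y/p,(\sigma_pg)\bG)$ on $\mathcal Y=\R_+\times\bU/\bG$ commute and are $p^D$-to-one. Counting fibers gives a Chinese remainder theorem, as in \cite{MRTTZ}: for $p\ne p'$,
\begin{equation}\label{CRT}
\sigma_{p'}v=\sigma_pv'\quad\Longrightarrow\quad\text{there is a unique $\Phi$ with $\sigma_p\Phi=v$ and $\sigma_{p'}\Phi=v'$.}
\end{equation}

Fix a right-invariant Riemannian metric on $\mathsf U$. Let $d_y(g,g')$ be the largest distance between $g(x)$ and $g'(x)$ for $x\in I_y$, and use the same symbol for the quotient metric on $\bU/\bG$. Affine substitutions make all the spaces $(\bU,d_y)$ isometric, and $\sigma_t$ carries $d_y$ to $d_{y/t}$. Give $\mathcal Y$ the measure $dy/y$ times the Haar measure in which unit $d_y$-balls of $\bU$ have volume $1$. Each $\sigma_p$ preserves this measure locally.

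There is $c>0$ such that, for $g,\gamma\in\bU$,
\begin{equation}\label{sep}
\text{$\gamma$ has denominator $\le c|I_y|$},\quad\gamma(0)\in\mathsf U(\Z),\quad d_y(g\gamma,g)\le c\quad\Longrightarrow\quad\gamma=1.
\end{equation}
Indeed, $\gamma$ and $g\gamma g^{-1}$ have the same first non-zero superdiagonal. Its entries are smaller than $1$ on $I_y$. The bound on the denominator forces them to be constant, and then they are integers, hence zero.

For $V\subset\mathcal Y$, let $V[y]$ be the set of $\xi$ such that $(y',\xi)\in V$ for some $y'\in I_y$. Balls covering $V[y]$ are $d_y$-balls. Put $\eta=(\log N)^{-2}$.

\begin{Proposition}\label{tower}
There are $P$ with $\log P/\LL\to\infty$ and $\log H/\log P\to\infty$, a set $\cP$ of $\gg P/\log P$ primes $p\sim P$, and non-empty sets $V_j\subset\mathcal Y$ for $0\le j\le\log N$, with the following properties.
\begin{itemize}
\item[(a)] If $(y,g\bG)\in V_0$, then $y\asymp Z$ and \eqref{corr} holds for $g$. Each $V_0[y]$ is covered by $O(1)$ balls of radius $c/4$.
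\item[(b)] For $j\ge1$, each point of $V_j$ is sent into $V_{j-1}$ by $\sigma_p$ for at least $\eta_j|\cP|$ primes $p\in\cP$. Here $\eta_1\gg1$, and $\eta_j=\eta$ for $j\ge2$.
\item[(c)] Each $V_j[y]$ is covered by $M_j\le(\log N)^{O(j+1)}$ balls of radius $\eta$.
\end{itemize}
\end{Proposition}

\begin{Lemma}\label{weyl}
There is $C=C(r,s)$ with the following property. Let $W\ge2$ and $U,L\ge W^C$, and let $g\in\bU$ be such that $g(0)$ has entries in $[0,1]$. Suppose that some set of at least $U/W$ integers in $[1,U]$ has the property that any two of its elements $u,u'$ satisfy
\[
\sigma_ug=\varepsilon\,(\sigma_{u'}g)\,\gamma,
\]
with $\varepsilon$ bounded by $W$ on $[0,L]$ and $\gamma$ of denominator at most $W$. Then $g=\varepsilon\gamma$, where $\varepsilon$ is bounded by $W^C$ on $[0,UL]$, $\gamma$ has denominator at most $W^C$, and $\gamma(0)=1$.
\end{Lemma}

\subsection{Proof of Theorem \ref{E} assuming Proposition \ref{tower} and Lemma \ref{weyl}}

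The zero-free half-plane of Remark \ref{qrh} and Perron's formula give, for every character $\chi$ modulo $q$, every real $\tau$, and $P\le x\le2P$,
\begin{equation}\label{primes}
\sum_{P<p\le x}\chi(p)p^{i\tau}\log p=1_{\chi=\chi_0}\int_P^xt^{i\tau}\,dt+O\big(P^{9/10}\log^2(q(2+|\tau|))\big).
\end{equation}
Since $\log N=P^{o(1)}$, the error is $P^{9/10+o(1)}$ when $q,|\tau|\le\exp(O(\log^2N))$.

\step{Step 1: a phase at the top.} Let $K$ be a large constant and put $J=2\lceil K\log N/\log P\rceil$. Pick $\Phi=(y,g\bG)\in V_J$, with the entries of $g(0)$ in $[0,1]$. Put $U=(2P)^{J/2}=N^{K+o(1)}$.

By (b), there are at least $(\eta|\cP|/J)^{J/2}=UN^{-o(1)}$ distinct products $u$ of $J/2$ primes with $\sigma_u\Phi\in V_{J/2}$. The points $y/u$ lie in $N^{1+o(1)}$ intervals $I_{y'}$, and $M_{J/2}=N^{o(1)}$. So at least $U/N^2$ of these $u$ share one interval $I_{y'}$ and one ball from (c).

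A polynomial that is bounded on $I_{y'}$ is bounded by $N^{O(1)}$ on $[0,4y/U]$. Lemma \ref{weyl} therefore applies with $L=4y/U$. We get $g=\varepsilon\gamma$, where $\varepsilon$ is bounded by $N^{O(1)}$ on $[0,4y]$, $\gamma$ has denominator $q\le N^{O(1)}$, and $\gamma(0)=1$. These exponents do not depend on $K$. The coset $(\sigma_a\gamma)\bG$ depends only on $a\bmod q^r$.

\step{Step 2: its descendants are numerous.} Give $\R_+\times(\Z/q^r\Z)^\times$ the measure $dt/t$ times the uniform probability measure. Put $\cU_J=\{1\}$ and
\[
\cU_{j-1}=\{up:\ u\in\cU_j,\ p\in\cP,\ p\nmid q,\ \sigma_{up}\Phi\in V_{j-1}\},\qquad A_j=\bigcup_{u\in\cU_j}[u,(1+N^{-C_1})u]\times\{u\bmod q^r\}.
\]
Choose $C_1\ge2$, independently of $K$, so large that $\sigma_t\varepsilon$ is within $1/N$ of $\sigma_u\varepsilon$ on $[0,2y/u]$ for $t$ in the interval attached to $u$.

Each $A_j$ is a union of polynomially many intervals. So the part of $1_{A_j}$ with frequencies $|\tau|>\exp(\log^2N)$ is negligible. By (b), \eqref{primes} and Plancherel's theorem,
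\[
\eta_j|A_j|\ll\E_{p\sim P,\ p\nmid q}\,|pA_j\cap A_{j-1}|\ll|A_j||A_{j-1}|+P^{-1/11}\big(|A_j||A_{j-1}|\big)^{1/2}.
\]
Hence either $|A_{j-1}|\gg\eta_j$ or $|A_{j-1}|\ge P^{1/6}|A_j|$. We have $|A_J|\ge N^{-O(1)}$, with an exponent independent of $K$. For large $K$ it follows that $|A_j|\gg\eta$ for all $j\le J/2$, and that $|A_0|\gg1$.

\step{Step 3: the denominator is bounded.} Let $j\ge0$ be minimal with $q^r\le H^{1/2}P^j$. Then $j\le J/2$. Some $t$ has $(t,a)\in A_j$ for a proportion $\gg\eta/J$ of the units $a$, and for a proportion $\gg1$ if $j=0$.

The corresponding points $(\sigma_t\varepsilon)(\sigma_a\gamma)\bG$ are within $1/N$ of $V_j[y/t]$. Since $|I_{y/t}|\gg HP^j$, statement \eqref{sep} shows that two of them are equal if their distance is at most $c$. By (a) and (c), $(\sigma_a\gamma)\bG$ is therefore constant on a periodic set of integers $a$ of density at least $1/W$. Here $W=(\log N)^{O(j+1)}$ in general, and $W\ll\log 3q$ if $j=0$.

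Apply Lemma \ref{weyl} to $\gamma$, with $U$ and $L$ arbitrarily large. It gives $\gamma=\varepsilon'\gamma'$. The factor $\varepsilon'=\gamma\gamma'^{-1}$ has bounded denominator and is bounded on an arbitrarily long interval. So it is constant, and it equals $\varepsilon'(0)=1$. Thus $q\ll W^{C}$.

If $j\ge1$, this gives $q\le P^{o(j)}$, contrary to the minimality of $j$. So $j=0$, and $q=O(1)$.

\step{Step 4: a contradiction.} By (a), for every $(t,a)\in A_0$ the function $f$ correlates on $I_{y/t}$ with $F(\varepsilon(tn)\gamma(an)\mathsf U(\Z))$. As $q=O(1)$, we may fix $a$ and restrict $f$ to one residue class $n_0$ modulo $q^r$. The function $\phi(x)=1_{I_1}(x)F(\varepsilon(yx)\gamma(an_0)\mathsf U(\Z))$ is bounded and has total variation $N^{O(1)}$. For a large constant $B$ put
\[
\psi(z)=1_{[Z/B,BZ]}(z)\,\frac Rz\sum_nf(n)\phi(n/z).
\]
Since $|A_0|\gg1$, we have $\int|\psi|^2\,dz/z\gg1$.

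Let $\epsilon>0$ be small. The primes in $[P,H^{1/3}]$ have reciprocal sum tending to infinity. By \eqref{Ell}, this range contains an interval $(P',(1+\epsilon)P']$ on which
\[
\psi(z)=\frac{Rp}z\sum_nf(pn)\phi(pn/z)+o(1),
\]
in mean square over the primes $p$ and over $z\in[Z/B,BZ]$. Let $\cP'$ be the largest color class in this interval. For $p\in\cP'$ the main term depends only on $z/p$. So $\psi(z)$ and $\psi(zp'/p)$ agree in mean square, apart from boundary terms. The Mellin transform $\hat\psi$ therefore satisfies
\[
\int|\hat\psi(\tau)|^2\ \E_{p,p'\in\cP'}|p^{i\tau}-p'^{\,i\tau}|^2\,d\tau\ll\epsilon.
\]

Let $T_0$ be large in terms of $\epsilon$, and suppose $T_0\le|\tau|\le\exp(\log^2N)$. By \eqref{primes} and the Erd\H os--Tur\'an inequality, $p^{i\tau}$ is nearly equidistributed on the circle as $p$ runs over all primes of the interval. Since $\cP'$ contains a positive proportion of these primes, the inner average is $\gg1$, independently of $\epsilon$. Larger frequencies are negligible, because $\psi$ has variation $N^{O(1)}$.

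For small $\epsilon$ it follows that $|\hat\psi(\tau)|\gg1$ for some $|\tau|\le T_0$. But
\[
\hat\psi(\tau)=\Big(R\int\phi(x)x^{i\tau}\,dx\Big)\sum_{Z/B\le n\le BZ}\frac{f(n)}{n^{1+i\tau}}+O(1/R),
\]
which is $o(1)$ by \eqref{unbiased} and partial summation. This contradiction proves Theorem \ref{E}. \qed

\subsection{Proof of Proposition \ref{tower}}

\step{Step 1: a large sieve.} This step follows \cite{MRTTZ}. By Fourier expansion we may assume that $F$ transforms by a character of the center of $G$. Minimality of $\dim G$ forces the identity component of the kernel of this character to be trivial. So the center is one-dimensional and the character is non-trivial.

Call $g$ \emph{$M$-irrational} on an interval if there is no non-trivial horizontal character $\chi\colon G\to\R$ of size at most $M$ such that $\chi\circ g$ differs from an element of $\Z[x]$ by at most $M$ on that interval. If there is such a character, we can factor $g$ through $\ker\chi$, up to a bounded factor and a factor of bounded denominator. On shorter intervals and residue classes, $F(g(n)\Gamma)$ is then approximated by nilsequences of lower dimension. So by minimality, for any fixed $M$, we may assume that the $g_y$ in \eqref{corr} are $M$-irrational on $I_y$.

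Then $\sigma_pg_y$ is $M$-irrational on $I_{y/p}$ for all but $O(1)$ primes $p\le H^{o(1)}$. Indeed, suppose that two primes $p,p'$ fail with the same $\chi$ and with integer polynomials $\beta,\beta'$. The difference $\beta(x/p)-\beta'(x/p')$ is bounded on $I_y$ and has denominator $H^{o(1)}$, so it is constant. This forces $\beta(x/p)\in\Z[x]$, a contradiction.

Fix a bounded function, a long interval $I_x$, and $\delta'>0$. We claim that if $M$ is large, then the $M$-irrational $g$ whose nilsequences have correlation at least $\delta'$ with this function lie in $O(1)$ unit balls of $\bU/\bG$.

By Cauchy--Schwarz, a maximal family of such $g$ with pairwise correlations at most $\delta'^2/2$ has $O(1)$ members. Every other such $g$ correlates with a member $g'$. The factorization theorem \cite[Theorem 1.19]{GT2} writes $(g,g')$ as a product of three polynomial sequences. The first is bounded and the third has bounded denominator. The second is totally equidistributed, to high accuracy, in a rational subgroup $G'\le G\times G$ from a finite list independent of $M$.

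By irrationality, $G'$ projects onto both factors. Its intersection with either factor is therefore a connected normal subgroup of $G$. If this intersection were non-trivial it would contain the center, and the correlation would be negligible. So $G'$ is the graph of a rational automorphism $\vartheta$, and $g=\varepsilon\,\vartheta(g')\,\gamma$ with $\varepsilon$ bounded and $\gamma$ of bounded denominator. This proves the claim.

\step{Step 2: the sets $V_j$.} Let $\epsilon>0$ be a small constant. We may take the set of $y$ in \eqref{corr} to be a union of intervals of length $\epsilon H$, on each of which $g_y$ is constant. Let $V_0$ consist of the pairs $(y,\xi)$ with $y$ in this set and $d_y(\xi,g_y\bG)<\epsilon$. Then (a) holds, and so does (c) for $j=0$. By \eqref{sep}, $V_0$ has measure $\asymp1$.

By \eqref{Ell} we can choose $P$, with the stated growth, such that $f(p\,\cdot)$ correlates with $F(\sigma_pg_y)$ on $I_{y/p}$ for a proportion $1-o(1)$ of the pairs $(y,p)$ with $p\sim P$. Let $\cP$ be the largest color class of primes $p\sim P$, and put $\pi=|\cP|$.

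Let $B_p\subset V_0$ be the part where this correlation holds and $\sigma_pg_y$ is $M$-irrational. The function $f(p\,\cdot)$ is the same for all $p\in\cP$. So Step 1 shows that $\bigcup_p\sigma_pB_p$ has measure $O(1)$. By \eqref{sep}, $\sigma_p$ is injective on $B_p$. Write $\sigma_{p*}$ for summation over fibers. Cauchy--Schwarz gives
\begin{equation}\label{ray}
\Big\|\sum_{p\in\cP}\sigma_{p*}(\psi1_{B_p})\Big\|^2\ge\mu\,\pi^2\|\psi\|^2
\end{equation}
in $L^2(\mathcal Y)$, with $\psi=1_{V_0}$ and $\mu=\mu_0\gg1$.

Put $\eta_1=\mu_0/2$. For $j\ge1$, define $V_j$ to be the set of all points with the property in (b). It remains to prove (c) and to show that these sets are non-empty.

\step{Step 3: counting walks.} The next count is in the spirit of arguments for rainbow cycles; compare \cite{J}. Fix $j\le\log N$ and $y\gg ZP^j$, and put $\ell=\lceil j/(4rs)\rceil+4D+40$. Call $\xi'$ a \emph{$p$-neighbor} of $\xi=g\bG$ if $d_y(\xi',g\gamma\bG)\le2\eta$ for some $\gamma\in\bG_p\setminus\bG$.

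Call a non-empty set $\mathcal T$ of pairs $(\xi,p)$, $p\in\cP$, \emph{branching} if it has the following property. For each $(\xi,p)\in\mathcal T$ there are at least $\sqrt P$ primes $p'$ such that $(\xi',p')\in\mathcal T$ for some $p$-neighbor $\xi'$ of $\xi$. We claim that
\begin{equation}\label{walk}
\text{the points of a branching set cannot be covered by $P^{\ell/4}$ balls of radius $\eta$.}
\end{equation}

Starting from a fixed pair, walk $\ell$ steps from neighbor to neighbor, using distinct primes. At least $(\sqrt P/2)^{\ell-1}/\ell!>P^{\ell/4}$ different sets of primes occur.

Suppose that two walks end in the same ball. By right invariance, for some $\gamma_0\in\bG$,
\[
d_y(g\gamma_1\cdots\gamma_\ell,\ g\gamma_1'\cdots\gamma_\ell'\gamma_0)\le(4\ell+2)\eta\le c.
\]
The denominators involved are at most $(2P)^{2rs\ell}\le c|I_y|$. So \eqref{sep} gives $\gamma_1\cdots\gamma_\ell=\gamma_1'\cdots\gamma_\ell'\gamma_0$. If the prime $p$ belonging to $\gamma_i$ did not occur in the second walk, this identity would make $\gamma_i$ integral at $p$. Then $\gamma_i\in\bG$, which is false. So the two walks use the same set of primes, and \eqref{walk} follows.

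Note that the bound in (c) implies $M_jP^{D+2}\le P^{\ell/4}$.

\step{Step 4: proof of (c).} Assume (c) for $j$. Suppose that $V_{j+1}[y]$ contains a $10\eta$-separated set $\mathcal S$ with $\lceil4M_j/\eta\rceil$ elements. For $\xi\in\mathcal S$ and each $p$ with $\sigma_p\xi\in V_j[y/p]$, join $\xi$ to one ball of the cover of $V_j[y/p]$ that contains $\sigma_p\xi$. This graph has at least $\eta\pi|\mathcal S|$ edges and at most $\pi M_j$ balls.

Repeatedly remove balls of degree at most one and points of degree below $\eta\pi/2$. This removes at most $\pi M_j+\eta\pi|\mathcal S|/2$ edges, so some edges remain. Two distinct points joined to the same ball for $p$ are $p$-neighbors. The remaining edges thus form a branching set, contrary to \eqref{walk}. Hence we can take $M_{j+1}\ll M_j/\eta$, and (c) follows by induction.

\step{Step 5: the $V_j$ are non-empty.} Suppose that \eqref{ray} holds for a non-zero $\psi\ge0$ supported on $V_j$, and for sets $B_p\subset V_j$ on which $\sigma_p$ is injective. We show that the same holds at level $j+1$ with
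\[
\mu'=\mu-\eta_{j+1}-O(P^{-1/5}).
\]
The total loss over $\log N$ levels is $\mu_0/2+o(1)$, so this will finish the proof.

Fix $y$. Form a graph whose vertices are the pairs $(p,v)$, where $v\in V_j$ has first coordinate $y/p$. Join $(p,v)$ to $(p',v')$ if
\[
p\ne p',\qquad v\in B_{p'},\qquad v'\in B_p,\qquad\sigma_{p'}v=\sigma_pv'.
\]
Call the point $\Phi$ given by \eqref{CRT} the \emph{lift} of this edge. By injectivity, a vertex has at most one neighbor for each $p'$. All lifts in a component have the same image under the composition of all the $\sigma_p$. So components are finite, and the choices below can be made measurably.

Give an edge the weight $\psi(v)\psi(v')$. The diagonal terms in \eqref{ray} total at most $\pi\|\psi\|^2$. So the integrated weight of all ordered edges, over all $y$, is at least $(\mu\pi^2-\pi)\|\psi\|^2$.

Call a vertex \emph{settled} if all its remaining edges have the same lift. Apply the following two rules for as long as possible.
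\begin{itemize}
\item If all but at most $\sqrt P$ edges at an unsettled vertex have the same lift, delete the exceptional edges.
\item Suppose that a settled vertex has an unsettled neighbor, and that its lift occurs on edges of at most $\sqrt P$ unsettled vertices. Delete its edges to unsettled vertices.
\end{itemize}
Each rule is used at most once at each vertex.

At the end every vertex is settled. Suppose not. Consider the pairs $(\xi,p)$ for which the vertex $(p,\sigma_p(y,\xi))$ is unsettled. Such a vertex has more than $\sqrt P$ edges whose lift is not $(y,\xi)$. Either all of them lead to unsettled vertices, or one leads to a settled vertex. In the second case, the lift of that edge occurs at more than $\sqrt P$ unsettled vertices, and these have distinct primes. So the pairs form a branching set. Its points are covered by $\pi(2P)^DM_j$ balls, contrary to \eqref{walk}.

The deleted edges can be oriented with out-degree at most $2\sqrt P$, and all degrees are at most $\pi$. By Cauchy--Schwarz, their integrated weight is
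\[
\ll(\pi\sqrt P)^{1/2}\,\pi\|\psi\|^2\ll P^{-1/5}\pi^2\|\psi\|^2.
\]

Let $B_p'$ be the set of lifts of the remaining edges at vertices $(p,v)$. Since all vertices are settled, $\sigma_p$ is injective on $B_p'$. Put $\psi_1=\sum_p1_{B_p'}\cdot(\psi\circ\sigma_p)$. Then $\|\psi_1\|^2$ is at least the weight of the remaining ordered edges.

Outside $V_{j+1}$, the sum defining $\psi_1$ has fewer than $\eta_{j+1}\pi$ non-zero terms. By Cauchy--Schwarz and injectivity, that region contributes at most $\eta_{j+1}\pi^2\|\psi\|^2$. So $\psi'=\psi_11_{V_{j+1}}$ satisfies $\|\psi'\|^2\ge\mu'\pi^2\|\psi\|^2$. Finally $\|\psi'\|^2=\langle\sum_p\sigma_{p*}(\psi'1_{B_p'}),\psi\rangle$, and hence
\[
\Big\|\sum_p\sigma_{p*}(\psi'1_{B_p'})\Big\|^2\ge\frac{\|\psi'\|^4}{\|\psi\|^2}\ge\mu'\pi^2\|\psi'\|^2.
\]
This is \eqref{ray} for $\psi'$ and the sets $B_p'\cap V_{j+1}$. \qed

\subsection{Proof of Lemma \ref{weyl}}

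We clear the superdiagonals of $g$ one at a time, replacing $W$ by $W^{O(1)}$ at each stage. Suppose that the first $m-1$ of them vanish. On those superdiagonals $\varepsilon$ agrees with $\gamma^{-1}$. A polynomial of denominator $W^{O(1)}$ that is bounded by $W^{O(1)}$ on $[0,L]$ is constant. So $\varepsilon$ and $\gamma$ are both constant there.

On the $m$-th superdiagonal, $\sigma_ug-\sigma_{u'}g$ therefore equals $\varepsilon+\gamma$ up to a constant. Let $\sum_i\alpha_ix^i$ be an entry of $g$ on this superdiagonal, and let $i\ge1$. Fix $u'$, and fix the denominator $q$ of $\gamma$ by the pigeonhole principle. Then $q\alpha_iu^i$ lies modulo $1$ in an interval of length $W^{O(1)}L^{-i}$, for at least $UW^{-O(1)}$ values of $u\le U$.

By the polynomial recurrence lemma \cite[Lemma 4.5]{GT2}, $\alpha_i$ is within $W^{O(1)}(UL)^{-i}$ of a rational with denominator $W^{O(1)}$. Split $\alpha_0$ into its integer and fractional parts. We obtain $g=\varepsilon_mg'\gamma_m$, where $\varepsilon_m$ is bounded by $W^{O(1)}$ on $[0,UL]$, $\gamma_m$ has denominator $W^{O(1)}$, and the first $m$ superdiagonals of $g'$ vanish.

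The hypothesis passes to $g'$, so we can continue until $g=\varepsilon\gamma$. The matrix $\gamma(0)=\varepsilon(0)^{-1}g(0)$ is bounded by $W^{O(1)}$, and we absorb it into $\varepsilon$. \qed

\section{Applications of Theorem \ref{C}}

We now prove Theorems \ref{A} and \ref{B} and their corollaries. The link with Theorem \ref{C} is the following statement, which is proved in Subsection 5.2.

\begin{Proposition}\label{centered}
Let $b_1,\dots,b_k$ be $[-\frac12,\frac12]$-valued orbit sequences of finitely generated multiplicative systems. Let $\delta>0$, and let $q=w!$ with $w$ sufficiently large. Suppose that each $\phi_i$ is one of $b_i$, $b_i^{q,N}$ and $b_i-b_i^{q,N}$, and that the third option occurs at least once. Then
\[
\limsup_{N\to\infty}\Big|\E_{n\le N}\prod_i\phi_i(n+h_i)\Big|\le\delta.
\]
\end{Proposition}

\subsection{Proofs of Theorems \ref{A} and \ref{B} assuming Proposition \ref{centered}}

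\begin{proof}[Proof of Theorem \ref{B}]
By multilinearity we may assume that the $b_i$ take values in $[-\frac12,\frac12]$. Replace $b_i$ by $b_i^{q,N}$ one index at a time, using Proposition \ref{centered}. This gives the first assertion. In the aperiodic case we have $b_i^{q,N}=\E_{n\le N}b_i(n)+o(1)$ for fixed $q$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We use the familiar large deviation argument that leads from Chowla's conjecture to Sarnak's. Let $a$ and $b$ be orbit sequences of the additive and the multiplicative system. We may assume that both are real, with $|a|\le1$ and $|b|\le\frac12$.

Let $0<\epsilon<\frac12$ and let $H$ be large. Since the entropy is zero, there is a set $\mathcal C\subset[-1,1]^H$ with at most $e^{\epsilon^2H}$ elements that approximates every block $(a(n+h))_{h\le H}$ to within $\epsilon$.

By Proposition \ref{centered}, we can choose $q$ so that $\phi=b-b^{q,N}$ has the following property for large $N$: its correlation along each non-empty subset of $\{1,\dots,H\}$ is at most $2^{-H}$ in modulus. Use the inequality $e^x\le e^{x^2}(1+x)$, valid for $|x|\le\frac12$. For $c\in\mathcal C$ it gives
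\[
\E_{n\le N}\exp\Big(\pm\epsilon\sum_{h\le H}c_h\phi(n+h)\Big)\le e^{\epsilon^2H}\,\E_{n\le N}\prod_{h\le H}\big(1\pm\epsilon c_h\phi(n+h)\big)\le2e^{\epsilon^2H}.
\]
Summing over $c$ and both signs and applying Jensen's inequality, we find
\[
\E_{n\le N}\max_{c\in\mathcal C}|\E_{h\le H}c_h\phi(n+h)|\le2\epsilon+\frac{\log4}{\epsilon H}\le3\epsilon.
\]
Hence $\limsup_N|\E_{n\le N}\,a(n)(b-b^{q,N})(n)|\le4\epsilon$.

It remains to note that
\[
\E_{n\le N}\,a(n)b^{q,N}(n)=\E_{n\le N}\,a(n)\cdot\E_{n\le N}\,b(n)+o(1).
\]
If the additive system is aperiodic, this holds because $b^{q,N}$ is bounded and has the fixed period $q$. If the multiplicative system is aperiodic, it holds because $b^{q,N}$ is constant up to $o(1)$. Now let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{centered}}

By taking a product we may assume that $b_i(n)=g_i(S_ny)$ in a single system $(Y,S)$ with $d$ generators. Bergelson and Richter prove that in every finitely generated system, for every continuous $g$ and every point $y$,
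\begin{equation}\label{BRinv}
\E_{n\le N}\,g(RS_ny)=\E_{n\le N}\,g(S_ny)+o(1)\qquad\text{whenever}\quad\sum_{p:\,S_p=R}\frac1p=\infty.
\end{equation}
This is established in \cite[Subsection 3.2]{BR}, in the part of the proof of their Theorem B that makes no use of unique ergodicity.

We first show that $M(z)=\E_{n\le z}\,g(S_ny)$ satisfies
\begin{equation}\label{slow}
M(z)=M(N)+o(1)\qquad\text{uniformly for }|\log(z/N)|\ll\LL.
\end{equation}
Apply \eqref{TK} to all primes with $(\log N)^{1/3}\le\log p\le(\log N)^{1/2}$. Generators with a convergent reciprocal sum carry weight $o(1)$. So \eqref{BRinv} gives $M(z)=\E_p^{\log}M(z/p)+o(1)$. The function $t\mapsto M(e^t)$ is Lipschitz up to $o(1)$. By the prime number theorem, the last average is therefore, up to $o(1)$, the average of $M(ze^{-t})$ against $dt/t$ on $[(\log N)^{1/3},(\log N)^{1/2}]$. A translation by $O(\LL)$ changes this measure by $o(1)$, and \eqref{slow} follows.

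Now consider the finitely generated system $Y\times\Z/q\Z$, in which $n$ acts by $(y,a)\mapsto(S_ny,na)$. By Dirichlet's theorem, some generator $R$ has the following property: for at least $\varphi(q)/d$ units $c$, the primes with $S_p=R$ and $p\equiv c\pmod q$ have divergent reciprocal sum. For each such $c$, \eqref{BRinv} gives
\[
\E_{n\le N}\,g_i(S_ny)1_{n\equiv ca}=\E_{n\le N}\,g_i(RS_ny)1_{n\equiv a}+o(1).
\]
The right side does not depend on $c$. The ratios of these units generate a subgroup $\mathcal H\le(\Z/q\Z)^\times$ of index at most $d$. After changing $b_i^{q,N}$ by $o(1)$, we may thus assume that it is invariant under multiplication by $\mathcal H$.

Color each large prime $p$ by the pair $(S_p,p\mathcal H)$. All the $\phi_i$ are compatible with this coloring. It has at most $d^2$ colors, whatever the value of $q$. Let $C$ be the constant of Theorem \ref{C} for $d^2$ and $\delta/2$, and take $w\ge C$.

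Suppose that the conclusion fails, and that $\phi_1=b_1-b_1^{q,N}$, say. For infinitely many $N$, the correlation is then at least $\delta/2$ on some range $n\sim N'$ with $N'\asymp N$. So $\phi_1$ is $C$-biased at some $z$ with $|\log(z/N)|\ll\LL$, to a modulus that divides $q$. But \eqref{slow}, applied in $Y\times\Z/q\Z$, shows that the sum of $\phi_1$ up to $z$ over any class modulo $q$ is $o(z)$. This is a contradiction. \qed

\subsection{Proofs of Corollaries \ref{sarnak} and \ref{chowla}}

Let $T$ be the shift on the orbit closure of a bounded sequence $F$, and put $S_n=T^{\Omega(n)}$. This system has one generator, and $F(\Omega(n))$ is one of its orbit sequences.

We check that it is aperiodic. Let $b$ be any orbit sequence. The argument of Subsection 5.2 with $d=1$ shows that $b^{q,N}(a)$ depends only on $\gcd(a,q)$, up to $o(1)$. By \eqref{BRinv} and \eqref{slow}, the average of $b$ over the multiples of any divisor of $q$ is $\E_{n\le N}b(n)+o(1)$. M\"obius inversion now shows that $b^{q,N}$ is constant up to $o(1)$.

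Theorem \ref{A} therefore gives the first assertion of Corollary \ref{sarnak}, and Theorem \ref{B} gives \eqref{functional}. The statements about $\lambda$ follow from the prime number theorem in the form $\E_{n\le N}\lambda(n)\to0$. Finally, in a uniquely ergodic system we have $\E_{n\le N}f(T^{\Omega(n)}x)\to\int f\,d\mu$ by \cite[Theorem A]{BR}. Together with \eqref{functional} and the Stone--Weierstrass theorem, this gives the equidistribution statement. \qed

\end{document}
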